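\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\tA}{\tilde{\mathcal A}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cn}{\cdot\nabla}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{The Strong Onsager Conjecture for Ideal MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct weak solutions of the three-dimensional ideal MHD equations that are H\"older continuous with every exponent below $1/3$ and dissipate energy at every point of space-time: the defect in the local energy balance is a continuous, strictly positive function. The threshold $1/3$ is sharp. The magnetic field has no zeros and has nonzero helicity, cross-helicity is not conserved, and uncountably many of these solutions share their initial data. Strictly dissipative solutions of this regularity accumulate at every analytic solution without magnetic null points. The main new ingredient is a family of Alfv\'en wave packets, which stores and carries the energy that the Nash perturbation exchanges with smaller scales.
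\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ideal incompressible MHD equations for a velocity $v$, a magnetic field $B$ and a total pressure $p$ on $\T^3=(\R/2\pi\mathbb Z)^3$ are
\begin{equation}\label{MHD}
\begin{cases}
\partial_tv+\ddiv(v\otimes v-B\otimes B)+\nabla p=0,\\
\partial_tB+\curl(B\times v)=0,\\
\ddiv v=\ddiv B=0.
\end{cases}
\end{equation}
The \emph{dissipation} of a continuous weak solution is the distribution $\varepsilon$ defined by
\begin{equation}\label{LEB}
\partial_t\frac{|v|^2+|B|^2}{2}+\ddiv\Big[\Big(\frac{|v|^2+|B|^2}{2}+p\Big)v-(v\cdot B)B\Big]=-\varepsilon .
\end{equation}
The \emph{local energy inequality} is the condition $\varepsilon\ge0$. If $v,B\in C^\gamma$ with $\gamma>1/3$, then $\varepsilon=0$ by the commutator estimates of \cite{CKS,DR}. The strong form of Onsager's conjecture asks for solutions with $\varepsilon\ge0$ and $\varepsilon\ne0$ at every exponent below $1/3$. We prove it for \eqref{MHD}, with a magnetic field that vanishes nowhere. Write $C^{1/3-}=\bigcap_{\gamma<1/3}C^\gamma(\T^3\times[0,1])$.

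\begin{theorem}[Main Theorem]\label{main}
Let $e\in C^1([0,1];(0,\infty))$, $\eta>0$ and $\bar B=(0,\sin x_1,\cos x_1)$. There is a weak solution of \eqref{MHD} with $v,B\in C^{1/3-}$ whose dissipation is a continuous function and which satisfies
\[
|\varepsilon+e'(t)|+\big|\tfrac12|v|^2-e(t)\big|+|B-\bar B|\le\eta\qquad\text{on }\T^3\times[0,1].
\]
In particular, if $e'<0$ and $\eta$ is small, then $\varepsilon>0$ everywhere, and $B$ has no zeros, zero mean and nonzero magnetic helicity.
\end{theorem}

Small dissipation of any shape can be produced near any analytic solution without null points.

\begin{theorem}[General Backgrounds]\label{dense}
Let $(\bar v,\bar B)$ be a real-analytic solution of \eqref{MHD} on a neighbourhood of $\T^3\times[0,1]$ such that $\bar B$ has no zeros, and let $f\in C(\T^3\times[0,1])$. There are numbers $\eta_k\downarrow0$ and weak solutions $v_k,B_k\in C^{1/3-}$ with continuous dissipations $\varepsilon_k$ such that
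\[
(v_k,B_k)\to(\bar v,\bar B)\ \text{ in $C^\gamma$ for every }\gamma<1/3,\qquad \varepsilon_k/\eta_k\to f\ \text{ uniformly}.
\]
\end{theorem}

\begin{theorem}[Further Properties]\label{further}
Each solution in Theorems \ref{main} and \ref{dense} can be chosen from an uncountable family of solutions with the stated properties which coincide for $0\le t\le1/4$. No member of the family conserves the cross-helicity $\int v\cdot B$. Along every magnetic field line, $v$ and $B$ are H\"older continuous with every exponent below $1/2$.
\end{theorem}

\subsection{Context}
Consider smooth solutions of viscous, resistive MHD that converge strongly in $L^3$ as the viscosity and the resistivity tend to zero. Whatever the ratio of the two coefficients, the limit satisfies the local energy inequality. A weak solution that creates energy somewhere therefore cannot be such a limit, even if its total energy decreases. The distribution $\varepsilon$ is also the quantity measured by the third-order law of MHD turbulence \cite{PP,Ga}.

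Theorems \ref{main} and \ref{further} show that the ideal equations admit an everywhere positive energy flux to small scales at almost the Goldreich--Sridhar regularity \cite{GoSr}, which is $1/3$ across the field and $1/2$ along it. They also show that the local energy inequality does not restore uniqueness in $C^{1/3-}$.

We do not reach the exponent $1/3$ itself, and we prescribe $\varepsilon$ only up to a small uniform error. We make no claim about the local cross-helicity balance, or about whether our solutions are ideal limits.

\subsection{Overview of the Literature}
For the Euler equations, Onsager's conjecture was proved by Isett \cite{I1} within the programme started in \cite{DS}, and in two dimensions by Giri and Radu \cite{GR}. The strong conjecture was formulated in \cite{I2}, where the local energy inequality was obtained for $\gamma<1/15$. De Lellis and Kwon \cite{DK} reached $\gamma<1/7$. Giri, Kwon and Novack \cite{GKN} proved the $L^3$-based version with intermittent solutions, and they identified $1/4$ as the apparent limit of Nash iterations in H\"older spaces. All these flows solve \eqref{MHD} with $B=0$.

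Genuinely three-dimensional weak solutions with $B\ne0$ first appeared in \cite{BBV,FLS1,FLS2}; they are not continuous. Miao, Nie and Ye \cite{MNY} reached $\gamma<1/3$ for fields depending on two coordinates, with zero magnetic helicity. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} obtained H\"older solutions with nonzero helicity by deforming the fields with volume-preserving maps. Giardi and Sz\'ekelyhidi raised the exponent to $\gamma<1/5$ in \cite{GS1}, which is our starting point, and to $\gamma<1/3$ in \cite{GS2}, which is the closest earlier result. These H\"older theorems concern the total energy and give no sign for $\varepsilon$. Our proof does not use their results.

\subsection{Overview of the Construction}
We take the following ideas from earlier work. Keeping the induction equation exact by deformations is due to \cite{EPP}. Generating the deformations by vector fields and working in charts adapted to $(v,B)$ is due to \cite{GS1}. Separating the waves by fast oscillations in time, and cancelling the resulting force by a mean flow, is due to \cite{GR} and was adapted to MHD in \cite{GS1,GS2}. The relaxed energy balance comes from \cite{I2}.

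\smallskip\noindent\textbf{The obstruction.}
Choose units in which the old stress $R$ and the old gradient $\nabla v$ have size one. Waves of frequency $\lambda$ leave a stress of size about $\lambda^{-1}$ and a gradient of size $\lambda$. The energy flux $R:\nabla v$ then oscillates with amplitude about one. In \cite{I2,DK} this oscillation is written as the divergence of a current, which has size $\lambda^{-1}$ at best. The next waves have amplitude $\lambda^{-1/2}$, so their cubic terms carry only $\lambda^{-3/2}$. This is the barrier described in \cite{GKN}.

\smallskip\noindent\textbf{Alfv\'en packets.}
We remove the oscillation in the same step in which it arises. We add Alfv\'en waves polarized along $B$, with a frequency slightly above $\lambda$. They behave like passive scalars. Their amplitudes store energy. If their time frequency is slightly detuned, the stress that sustains them does work and carries a current of size $\lambda^{-1}$ across the earlier waves. The flux of the packets oscillates too, but an Alfv\'en wave moves rapidly relative to the fluid. This oscillation is therefore the material derivative of a function as small as the new stress. No current error is left.

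\smallskip\noindent\textbf{No mollification.}
Mollification destroys the induction equation. We avoid it by propagating Gevrey bounds on all derivatives. A step enlarges the Gevrey constant by a fixed factor, and passing to the new units absorbs this loss. Factorial bounds were used in a similar spirit in \cite{AV}. We treat the deformations as flows in the slow and fast variables together, as in nonlinear geometric optics.

\subsection{Subsolutions and Iterative Proposition}
Let $\T^3_L=(\R/L\mathbb Z)^3$, $(\nabla v)^{ij}=\partial_jv^i$ and $(\ddiv R)^i=\partial_jR^{ij}$. Put
\[
D=\partial_t+v\cn,\qquad D_B=B\cn,\qquad \A^\pm=D\pm D_B,\qquad \mathcal M(v,B)=Dv-D_BB .
\]
A \emph{subsolution} is a smooth tuple $(v,B,p,R,\kappa)$, with $R$ symmetric and $\kappa$ scalar, such that
\[
\mathcal M(v,B)+\nabla p+\ddiv R=0,\qquad DB=D_Bv,\qquad\ddiv v=\ddiv B=0 .
\]
The second equation says that $D$ and $D_B$ commute. The \emph{dissipation} of the subsolution is
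\[
\varepsilon=-R:\nabla v-D\kappa .
\]
With $\mathsf e=\frac12(|v|^2+|B|^2)+\kappa$, the equations give
\begin{equation}\label{relLEB}
\partial_t\mathsf e+\ddiv\big[(\mathsf e+p)v-(v\cdot B)B+Rv\big]=-\varepsilon .
\end{equation}
A subsolution \emph{has scales} $(U,T,m)$ if $|Z_1\cdots Z_nf|\le n!^2$ for all $n\ge0$ and all
\begin{gather*}
Z_k\in\{TD,\ TD_B,\ UT\partial_1,\ UT\partial_2,\ UT\partial_3\},\\
f\in\{T\nabla v,\ T\nabla B,\ U^{-2}R,\ U^{-2}\kappa,\ m^{-1}TDB,\ m^{-1}TD_BB\}.
\end{gather*}
Measuring velocities in units of $U$, times in units of $T$ and lengths in units of $UT$ turns it into a subsolution with scales $(1,1,m/U)$. This multiplies $\varepsilon$ by $T/U^2$.

\begin{prop}[Iterative Proposition]\label{iter}
For every integer $N\ge3000$ there is $\lambda_*(N)$ with the following property. Let $\lambda\ge\lambda_*(N)$ and $\delta=\lambda^{-1/N}$. Let $(v,B,p,R,\kappa)$ be a subsolution on $\T^3_L\times[t_1,t_2]$ with scales $(1,1,m)$, where
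\begin{equation}\label{hyp}
m\ge1,\qquad \lambda^{40}m\le|B|\le L\le\lambda^N .
\end{equation}
Let $h=h(t)$ satisfy $|h^{(n)}|\le n!^2$ for $n\ge0$. Then there is a subsolution $(v',B',p',R',\kappa')$ on $\T^3_L\times[t_1+1,t_2-1]$ with scales
\[
\big(\delta^{-2}\lambda^{-1/2},\ \ \delta^3\lambda^{-1},\ \ \lambda^{-1}m+\delta^{-1}\big)
\]
such that:
\begin{enumerate}
\item[(i)] $W=(v'-v,B'-B)$ has zero spatial mean, $|W|\le\delta^{-2}$ and $|\nabla W|+|DW|\le\delta^{-3}\lambda$;
\item[(ii)] $|\varepsilon'-\varepsilon|\le\lambda^{-1/2}$;
\item[(iii)] the spatial mean of $v'\cdot B'-v\cdot B$ differs from $\delta^{-2}h(t)$ by at most $\frac14\delta^{-2}$;
\item[(iv)] the new subsolution up to time $t$ depends only on the old one and on $h$ up to time $t+1$.
\end{enumerate}
\end{prop}

\noindent\textbf{Plan of the proof.}
Section \ref{nash} cancels $R$ and puts the resulting energy flux into a normal form. Section \ref{alfven} cancels this normal form with Alfv\'en packets. Section \ref{conclusion} proves Proposition \ref{iter} and the theorems. The identities and estimates we use are proved in Sections \ref{lagr} and \ref{charts}, which do not depend on Sections \ref{nash}--\ref{conclusion}.

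\subsection{Parameters and Notation}
In the setting of Proposition \ref{iter} we put
\[
\Lambda=\lambda/\delta,\qquad \hat B=B/|B| .
\]
Constants $C$ depend only on $N$, and $\delta$ is small in terms of them. In particular $\log L\le\delta^{-1/4}$. We write $f=O(\rho)$ if
\begin{equation}\label{Odef}
|Z_1\cdots Z_nf|\le\rho\,C^{n+1}n!^2\qquad\text{for all }n\ge0,\ Z_k\in\{D,D_B,\partial_1,\partial_2,\partial_3\}.
\end{equation}
We write $f=O_\Lambda(\rho)$ if this holds with an extra factor $\Lambda^n$. A term is \emph{tiny} if it is $O(\lambda^{-2N})$. ``Gevrey'' always means Gevrey of order two.

A \emph{profile} is a function of $(x,t)$ and of some angles $\tau,\theta,\varphi\in\R/2\pi\mathbb Z$. It is evaluated by substituting \emph{phases} for the angles. The phase of $\tau$ is $t/\delta$, and the other phases are functions of $(x,t,\tau)$. In \eqref{Odef} the $Z_k$ act on a profile with the angles frozen, and derivatives in the angles and in any auxiliary parameters are also allowed among the $Z_k$. \emph{Everywhere else derivatives are total}, that is, computed by the chain rule, unless we say otherwise.

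Our identities remain true when constants are added to the phases, so they hold for the profiles themselves. We write $\av\cdot_\theta$ and $\av\cdot_\varphi$ for the means in $\theta$ and in $\varphi$, and $\av\cdot$ for the mean in $(\theta,\tau)$. These means commute with total derivatives. The operators $\partial_\theta^{-1}$ and $\partial_\tau^{-1}$ give the mean-zero primitives. Finally,
\[
\mathcal Rf=\nabla u+(\nabla u)^\top-(\ddiv u)\Id,\qquad u=\Delta^{-1}f,
\]
is symmetric and satisfies $\ddiv\mathcal Rf=f$ when $f$ has zero spatial mean.

\section{Nash--Galbrun Stage}\label{nash}

\subsection{Laminates}
Lemma \ref{chart} covers space-time by boxes carrying coordinates $(t,s,a_1,a_2)$ with $D=\partial_t$ and $D_B=\partial_s$. It also gives a partition of unity $\sum_j\eta_j^2=1$ and a colouring of the boxes.

A \emph{laminate} in a box consists of a function $\phi\in\{a_1,a_2,a_1+a_2\}$, a constant $c$, and a vector profile $\Xi\perp\nabla\phi$ with $\av\Xi_\theta=0$. Its \emph{moment} is
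\[
\mathbf m=\Big(\av{\Xi_\tau\otimes\Xi_\tau-c^2\,\Xi_\theta\otimes\Xi_\theta},\ \ \tfrac12\av{\Xi\times\Xi_\tau},\ \ \tfrac c2\av{\Xi\times\Xi_\theta}\Big)\in\mathcal V:=\mathrm{Sym}_3\times B^\perp\times B^\perp ,
\]
where the subscripts denote derivatives in the angles. The first entry is the mean stress. The other two will control the mean vector potentials. We need that control to cancel $R$ by a local formula, because a nonlocal change of the stress would alter the flux $R:\nabla v$.

Fix a Gevrey function $g(\tau)$, supported in a short arc, with $\av{g'^2}=1$. Put $g_0=\av{g^2}$ and $\zeta_k=\hat B\times\nabla a_k$. In each box we use twenty laminates.
\begin{itemize}
\item Let $(\phi,\zeta)$ be one of
\[
(a_1,\zeta_1),\ (a_2,\zeta_2),\ (a_1+a_2,\zeta_1+\zeta_2),\ (a_1,\hat B),\ (a_1,\zeta_1+\hat B),\ (a_2,\zeta_2+\hat B).
\]
Take $\Xi=\sqrt2\,g\,\zeta\cos\theta$ and $c\in\{0,\sqrt{2/g_0}\}$. The moments are $\pm(\zeta\otimes\zeta,0,0)$.
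\item Let $k\in\{1,2\}$ and $l\in\{0,1\}$. Take $\phi=a_k$, $c=(l^2+1/g_0)^{1/2}$ and
\[
\Xi=g\,\big(\zeta_k\cos(\theta+l\tau)\pm\hat B\sin(\theta+l\tau)\big).
\]
Since $\zeta_k\times\hat B=\nabla a_k$, the moments are $\pm\frac{g_0}2(0,\,l\nabla a_k,\,c\nabla a_k)$.
\end{itemize}
Thus the moments in box $j$ are $\pm\mathbf e_{j,1},\dots,\pm\mathbf e_{j,10}$ for a basis $(\mathbf e_{j,k})_k$ of $\mathcal V$. This basis and its dual are $O(1)$. We translate the profiles in $\tau$ so that laminates of different type or colour have disjoint $\tau$-supports, separated by a fixed distance.

Let $\mathbf d(x,t)=O(1)$ be a section of $\mathcal V$, and write $\mathbf d=\sum_kd_{j,k}\mathbf e_{j,k}$ in box $j$. We index the laminates by $i$. The laminate with moment $\pm\mathbf e_{j,k}$ receives the amplitude $\alpha_i=\eta_j(1\pm d_{j,k}/4)$. Then
\begin{equation}\label{moments}
\sum_i\alpha_i^2\mathbf m_i=\mathbf d,\qquad \sum_i\alpha_i^2\av{\partial_\tau\Xi_i\otimes\partial_\tau\Xi_i}\ge C^{-1}\Id .
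\end{equation}
Its potential and phase are
\[
\Theta_i=\frac{\delta\,\alpha_i}{\lambda|\nabla\phi_i|^2}\,\partial_\theta^{-1}\Xi_i\times\nabla\phi_i,\qquad\theta_i=\lambda\phi_i+c_is/\delta .
\]
The potential is supported in the set $E_i^0$ of those $(x,t,\tau)$ with $(x,t)\in\operatorname{supp}\eta_j$ and $\tau$ in the $\tau$-support of $\Xi_i$. These sets are disjoint. A single angle $\theta$, evaluated at $\theta_i$ near $E_i^0$, therefore serves for all laminates.

\begin{lemma}[Estimates on a Laminate]\label{lam}
The deformation generated by $\Theta_i$ in the sense of Lemma \ref{deform} has increments and potentials which are profiles supported in $E_i^0$. They satisfy
\begin{gather*}
w_i=\alpha_i\partial_\tau\Xi_i+O(\delta),\qquad b_i=\alpha_ic_i\partial_\theta\Xi_i+O(\delta),\qquad w_i\cn\theta_i,\ b_i\cn\theta_i,\ \psi_i=O(1),\\
P_i,\,Q_i=O(\delta)\nabla\phi_i+O(\lambda^{-1}),\\
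\av{P_i}_\theta=\tfrac\delta2\alpha_i^2\av{\Xi_i\times\partial_\tau\Xi_i}_\theta+O(\delta^2),\qquad
\av{Q_i}_\theta=\tfrac\delta2\alpha_i^2c_i\av{\Xi_i\times\partial_\theta\Xi_i}_\theta+O(\delta^2).
\end{gather*}
\end{lemma}

\begin{proof}
We drop the index except on the phase. We have $\nabla\theta_i=\lambda\nabla\phi+O(\lambda^{-39})$ and $\xi=\curl\Theta=\nabla\theta_i\times\partial_\theta\Theta+O(\delta/\lambda)$. Hence
\[
\xi=\delta\alpha\Xi+O(\delta/\lambda),\qquad\xi\cn\theta_i=O(\delta).
\]
Lift a vector profile $u$ to the vector field $(u,\,u\cn\theta_i)$ in the variables $(x,\theta)$. Lifted fields are tangent to the graphs $\theta=\theta_i+\text{const}$, so lifting commutes with flows, brackets and pushforwards. The lift of $\xi$ is $O(\delta)$. By Lemma \ref{calc}(c), its flow differs from the identity by $O(\delta)$, and $X_r=x+r\xi+O(\delta^2)$ as a profile.

The total derivatives $D$ and $D_B$ differ from the frozen ones by $\delta^{-1}\partial_\tau$ and $c\delta^{-1}\partial_\theta$. So the lifts of $[D,\xi]=\alpha\Xi_\tau+O(\delta)$ and $[D_B,\xi]=\alpha c\,\Xi_\theta+O(\delta)$ are $O(1)$. Pushing forward changes them by $O(\delta)$. With \eqref{wP} this gives the claims on $w$ and $b$.

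Next, $\beta=\Lie_D\Theta$ is $O(\lambda^{-1})$, and $\lambda\partial_\theta\beta=\alpha|\nabla\phi|^{-2}\,\Xi_\tau\times\nabla\phi+O(\delta)$. The chain rule gives
\[
(X_r)_*\beta=(\nabla X_{-r})^\top\beta\circ X_{-r}=\big(-r\lambda\,\partial_\theta\xi\cdot\beta+O(\delta^2)\big)\nabla\phi+O(\lambda^{-1}).
\]
Integrate in $r$, and integrate by parts in $\theta$. Since $\Xi\times\Xi_\tau$ is parallel to $\nabla\phi$, we obtain the claims on $P$. The proof for $Q$ is the same. All factors in the formula \eqref{psi} for $\psi$ are now known to be $O(1)$.
\end{proof}

\subsection{The Mean Displacement}
Let $H(x,t,\tau)=O(1)$ satisfy $\av H=0$. Let $Y_r$ be the flow of $\xi_Y=\curl\Theta_Y$, where $\Theta_Y=\delta^{3/2}H$, and put $Y=Y_1=x+O(\delta^{3/2})$. By \eqref{wP}, this deformation has $w_Y,b_Y,\psi_Y=O(\delta^{1/2})$ and
\begin{equation}\label{PY}
P_Y=\Lie_D\Theta_Y-\Lie_{\xi_Y}P^*,\qquad Q_Y=\Lie_B\Theta_Y-\Lie_{\xi_Y}Q^*,\qquad P^*,Q^*=O(\delta^{1/2}).
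\end{equation}
We deform $(v,B)$ first by all the laminates and then by $Y$. Equivalently, we deform first by $Y$ and then by the potentials $Y_*\Theta_i$. The result is $\tilde v=v+w$, $\tilde B=B+b$, where
\[
w=w_Y+\sum_iY_*w_i=\curl P,\qquad P=P_Y+\sum_iY_*P_i,
\]
and likewise $b=\curl Q$. By Lemma \ref{deform}, the identity \eqref{faraday} holds with $\psi=O(1)$.

From now on $\theta$ is evaluated at $\tilde\theta_i=\theta_i\circ Y^{-1}$ near $E_i=Y(E_i^0)$. All our profiles are independent of $\theta$ outside $E=\bigcup_iE_i$. Tildes on operators refer to $(\tilde v,\tilde B)$. For any function $f$,
\begin{equation}\label{conj}
\tA^\pm(f\circ Y^{-1})=\Big(\A^\pm f+\sum_i(w_i\pm b_i)\cn f\Big)\circ Y^{-1}.
\end{equation}
Lemma \ref{lam} therefore gives $\tA^\pm\tilde\theta_i=O(\delta^{-1})$ near $E_i$. Consequently
\begin{equation}\label{cost}
\text{$\tA^\pm$ map $O(1)$ profiles in $(x,t,\tau,\theta)$ to $O(\delta^{-1})$ profiles.}
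\end{equation}

The components of $\av P$ and $\av Q$ along $B$ are not controlled by $\mathbf d$, but they are almost divergences. Indeed $\hat B\cdot Y_*P_i=O(\lambda^{-1})$ by Lemma \ref{lam} and \eqref{straight}. Moreover $\av{\Lie_D\Theta_Y}=0$, and
\[
\hat B\cdot\Lie_{\xi_Y}P^*=\ddiv\big((P^*\cdot\hat B)\xi_Y\big)-P^*\cdot[\xi_Y,\hat B],
\]
where the last term is $O(\lambda^{-40})$ by \eqref{straight}. Set $\mathsf P=-\hat B\otimes\av{(P^*\cdot\hat B)\xi_Y}$, and define $\mathsf Q$ in the same way. Then $\mathsf P,\mathsf Q=O(\delta^2)$. With $\perp$ denoting the projection onto $B^\perp$, we get
\begin{equation}\label{meanP}
\av P=\av P^\perp+\ddiv\mathsf P+O(\lambda^{-1}),\qquad\av Q=\av Q^\perp+\ddiv\mathsf Q+O(\lambda^{-1}).
\end{equation}

\subsection{Choice of the Controls}
Let $\mathcal S$ be the stress in Lemma \ref{mom}, and let $\mathsf N=O(\delta^2)$ be the tensor which that lemma associates with $(\mathsf P,\mathsf Q)$. Put
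\[
S=\av{w\otimes w-b\otimes b}_\theta+\mathcal S\big(\av P_\theta,\av Q_\theta\big).
\]

\begin{lemma}[Averaged Equations]\label{controls}
There are $\mathbf d,H=O(1)$ and $\pi(x,t,\tau)=O(\delta^{-1/4})$ such that
\begin{equation}\label{avgeq}
\av S=R+\ddiv\mathsf N+O(\lambda^{-1}),\qquad\text{and}\qquad\ddiv(S-\av S)+\nabla\pi\ \text{ is tiny}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the following equation in $\mathcal V$:
\begin{equation}\label{eqd}
\Big(\av{w\otimes w-b\otimes b}+\mathcal S(\ddiv\mathsf P,\ddiv\mathsf Q)-\ddiv\mathsf N,\ \ \delta^{-1}\av P^\perp,\ \ \delta^{-1}\av Q^\perp\Big)=(R,0,0).
\end{equation}
By Lemma \ref{lam}, \eqref{moments} and \eqref{PY}, its left side is $\mathbf d+O(\delta^{1/2})$. The same estimates give $S=\delta^{-1/2}(\partial_\tau^2H)^\times+S_1$ with $S_1=O(1)$. Our second equation is
\begin{equation}\label{eqH}
H=\delta^{1/2}\partial_\tau^{-2}\Delta^{-1}\curl\ddiv\big(S_1-\av{S_1}\big).
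\end{equation}
Its right side is $O(\delta^{1/4})$ by Lemma \ref{CZ}. Lemma \ref{fixed} therefore gives $(\mathbf d,H)=O(1)$ solving \eqref{eqd} and \eqref{eqH} up to $O(\lambda^{-3N})$.

The first claim follows from \eqref{eqd} and \eqref{meanP}. For the second, apply $\delta^{-1/2}\partial_\tau^2\curl$ to \eqref{eqH}, use $\curl\curl=\nabla\ddiv-\Delta$, and take $\pi=-\Delta^{-1}\ddiv\ddiv(S_1-\av{S_1})$.
\end{proof}

\subsection{Reynolds Stress and Energy Flux}
Fix these controls and set $\tilde p=p+\pi$.

\begin{prop}[Nash--Galbrun Stage]\label{check}
There is a symmetric profile $\tilde R=O(\delta^{-1}\lambda^{-1})$ such that $\mathcal M(\tilde v,\tilde B)+\nabla\tilde p+\ddiv\tilde R$ is tiny. Moreover,
\begin{equation}\label{normal}
\tilde R:\nabla\tilde v+\varepsilon=\tA^-\kappa^++\tA^+\kappa^-+\partial_\theta\Gamma+O(\delta^{-1}\lambda^{-1})
\end{equation}
for profiles $\kappa^\pm=O(\delta^{-1})$ and $\Gamma=O(\delta^{-2})$, where $\av\Gamma_\theta=0$ and $\Gamma$ is supported in $E$.
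\end{prop}

\begin{proof}
\textbf{The stress.} By \eqref{cost},
\[
F=\mathcal M(\tilde v,\tilde B)-\mathcal M(v,B)=\tilde Dw+w\cn v-D_{\tilde B}b-b\cn B=O(\delta^{-1}).
\]
By Lemma \ref{mom}, $\av F_\theta=\ddiv S$. Let $\mathcal R_\theta$ be the operator of Lemma \ref{wkb} for the phases $\tilde\theta_i$, and put
\[
\tilde R=-\mathcal R_\theta\big(F-\av F_\theta\big)-\mathcal R\ddiv\big(\av S-R-\ddiv\mathsf N\big).
\]
The first claim follows from \eqref{avgeq}, Lemma \ref{CZ} and $\ddiv\ddiv\mathsf N=0$.

\smallskip\textbf{The flux in conservation form.}
Let $\Pi=\tilde R:\nabla\tilde v+\varepsilon$, which is $O(\delta^{-1})$. By Lemma \ref{energy}(a), up to a tiny term,
\[
\Pi=-D\kappa+\tfrac12\tilde D(|w|^2+|b|^2)-D_{\tilde B}(w\cdot b)+\ddiv(\pi w+\tilde Rw)+\mathcal N,\qquad\mathcal N=O(1).
\]
We average $\mathcal N$ and use \eqref{avgeq} and \eqref{faraday}:
\begin{align*}
\av{\mathcal N}={}&-\mathcal S(\av P,\av Q):\nabla v+\big(\Lie_D\av Q-\Lie_B\av P\big)\cdot\curl B-\curl\av P\cdot\ddiv R\\
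&+\ddiv\mathsf N:\nabla v-\ddiv\big(\av\psi\curl B\big)+O(\delta^{-1}\lambda^{-1}).
\end{align*}
Lemma \ref{energy}(b) puts the first line in conservation form, and $\ddiv\mathsf N:\nabla v$ is a divergence by Lemma \ref{mom}. We also have $\tilde Df=Df+\ddiv(fw)$ and $D_{\tilde B}f=D_Bf+\ddiv(fb)$. Therefore
\[
\av\Pi_\theta=D\kappa_1+D_B\mu+\ddiv J+\mathcal N_1+O(\delta^{-1}\lambda^{-1}),
\]
where $\kappa_1,\mu,J,\mathcal N_1=O(\delta^{-1/4})$ are independent of $\theta$, and $\mathcal N_1=\av{\mathcal N}_\theta-\av{\mathcal N}$ has zero mean.

\smallskip\textbf{Removing $J$ and $\mathcal N_1$.}
Put
\[
\bar w=\av w_\theta,\qquad G=\av{(w-\bar w)\otimes(w-\bar w)}_\theta,\qquad J_1=J-\kappa_1\bar w-\mu\av b_\theta .
\]
By \eqref{moments} and Lemma \ref{lam}, $\av G\ge C^{-1}\Id$. For a scalar $k(x,t,\tau)$ with $\av k=0$, define
\[
y=\av G^{-1}\av{J_1-k\bar w},\qquad\tilde\kappa=\kappa_1+k+(w-\bar w)\cdot y .
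\]
Then
\[
\av{\Pi-\tilde D\tilde\kappa-D_{\tilde B}\mu}_\theta=\big[\mathcal N_1+\ddiv(J_1-k\bar w-Gy)-Dk\big]+O(\delta^{-1}\lambda^{-1}).
\]
The bracket has zero mean in $\tau$, by the choice of $y$. If $k=O(1)$, it equals $-\delta^{-1}\partial_\tau k+O(\delta^{-1/4})$. After applying $\delta\partial_\tau^{-1}$, Lemma \ref{fixed} gives $k=O(1)$ for which the bracket is tiny. Now set $\kappa^\pm=(\tilde\kappa\mp\mu)/2$. Let $\partial_\theta\Gamma$ be $\Pi-\tilde D\tilde\kappa-D_{\tilde B}\mu$ minus its mean in $\theta$. The bounds follow from \eqref{cost}.
\end{proof}

\section{Alfv\'en Stage}\label{alfven}

We now add waves whose flux cancels the right side of \eqref{normal}.

\subsection{The Packets}
A packet must have the same transverse phase as any laminate it meets. Choose $O(1)$ cutoffs $\beta_i(x,t,\tau)\in[0,1]$ with disjoint supports, such that $\beta_i$ is supported over the box of laminate $i$ and equals one near $E_i^0$. The squares of the functions
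\[
\sin\big(\tfrac\pi2\beta_i\big),\qquad\eta_j\cos\Big(\tfrac\pi2\sum_i\beta_i\Big)
\]
add up to one. To a function of the first kind we attach $(\phi_i,s)$. To one of the second kind we attach the coordinates $(a_1,s)$ of box $j$.

Compose all these functions with $Y^{-1}$. We obtain cutoffs $\chi$ with $\sum\chi^2=1$, each with a pair $(\tilde\phi,\tilde s)$. By \eqref{conj} and Lemmas \ref{lam} and \ref{chart}, on the support of $\chi$ we have
\[
\tfrac12\le|\nabla\tilde\phi|\le2,\qquad\tA^\pm\tilde\phi=O(\lambda^{-1}),\qquad\tA^\pm\tilde s=\pm1+O(\lambda^{-40}),\qquad\nabla\tilde s=O(\lambda^{-40}).
\]

A \emph{packet} is a triple $\nu=(\chi,\sigma,\varsigma)$ with $\sigma,\varsigma\in\{\pm1\}$. The sign $\sigma$ selects the direction of propagation along the field, and $\varsigma$ selects the sign of the detuning. Each packet meets a bounded number of others. We can therefore give it a number $n_\nu\in\{10,10^2,\dots\}$, bounded by an absolute constant, so that packets which meet have different numbers. Its phase is
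\[
\varphi_\nu=n_\nu\big(\Lambda(\tilde\phi+\tilde s+\sigma t)+\varsigma\delta^{-2}t\big).
\]
On the support of $\chi$ it satisfies
\begin{equation}\label{phase}
\begin{gathered}
\tA^{\sigma}\varphi_\nu=2\sigma n_\nu\Lambda+O(\delta^{-2}),\qquad\tA^{-\sigma}\varphi_\nu=\varsigma n_\nu\delta^{-2}+O(\delta^{-1}),\\
\nabla\varphi_\nu=n_\nu\Lambda\nabla\tilde\phi+O(\lambda^{-38}).
\end{gathered}
\end{equation}
A \emph{harmonic} is a profile $\operatorname{Re}(Fe^{i\Phi})$, where $\Phi$ is $\varphi_\nu$, $2\varphi_\nu$ or $\varphi_\nu\pm\varphi_{\nu'}$ with $\nu\neq\nu'$, and $F(x,t,\tau,\theta)$ is supported where the packets involved are. By \eqref{phase},
\begin{equation}\label{nonres}
|\nabla\Phi|\ge\Lambda,\qquad\tilde D\Phi=n_\Phi\Lambda+O(\delta^{-2})\quad\text{with }n_\Phi\in\mathbb Z\setminus\{0\}.
\end{equation}
A gradient of $F$ costs at most $\lambda=\delta\Lambda$, so Lemma \ref{wkb} applies to harmonics.

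Let $d(x,t,\tau,\theta)=O(1)$ be supported in $E$, with $\av d_\theta=0$. We choose it below. Set
\[
A_\nu=\frac{\chi}{\sqrt2\,\delta}\Big(1+\frac\sigma2h-\delta^2\kappa^\sigma+\varsigma\delta^{1/2}d\Big)^{1/2},\qquad
u_\nu=\frac{\sqrt2\,\sigma A_\nu}{n_\nu\Lambda}\sin\varphi_\nu,\qquad u=\sum_\nu u_\nu .
\]
The expression under the root lies in $[\frac14,2]$, so $A_\nu=O(\delta^{-1})$. Moreover,
\begin{equation}\label{sums}
\sum_{\nu:\ \sigma=\pm}A_\nu^2=\delta^{-2}\Big(1\pm\frac h2\Big)-\kappa^\pm,\qquad\sum_\nu\varsigma A_\nu^2=2\delta^{-3/2}d .
\end{equation}
Let $f_\nu=\tA^+\tA^-u_\nu$. From \eqref{cost} and \eqref{phase},
\begin{equation}\label{uest}
\begin{gathered}
\tA^\sigma u_\nu=2\sqrt2A_\nu\cos\varphi_\nu+O(\delta^{-2}\lambda^{-1}),\qquad\tA^{-\sigma}u_\nu=O(\delta^{-2}\lambda^{-1}),\\
f_\nu=-2\sqrt2\,\varsigma n_\nu\delta^{-2}A_\nu\sin\varphi_\nu+O(\delta^{-2}).
\end{gathered}
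\end{equation}

\subsection{The Deformation}
By \eqref{straight}, the derivatives of $\hat B$ and the field $\hat B\cn\tilde v$ are $O_\Lambda(\lambda^{-38})$, and $\hat B\cn$ maps $O_\Lambda(1)$ to $O_\Lambda(\lambda^{-38})$. We call a term \emph{negligible} if it contains such a factor, and we write $\simeq$ for equality up to negligible terms. Each negligible term below undergoes fewer than ten further operations, each costing at most $\lambda^2$. So all of them are $O_\Lambda(\lambda^{-20})$.

Let $G_\nu=\mathcal R_{\varphi_\nu}(u_\nu\hat B)\hat B$, so that $\ddiv G_\nu\simeq u_\nu$. Put $\Theta_\nu=\hat B\times G_\nu$ and $\xi_\nu=\curl\Theta_\nu$. Expanding the curl gives $\xi_\nu\simeq u_\nu\hat B$. Hence
\[
w_\nu:=[\tilde D,\xi_\nu]\simeq(\tilde Du_\nu)\hat B,\qquad b_\nu:=[D_{\tilde B},\xi_\nu]\simeq(D_{\tilde B}u_\nu)\hat B .
\]
We define $(v',B')=(\tilde v+w^a,\tilde B+b^a)$ as the deformation of $(\tilde v,\tilde B)$ generated by $\Theta^a=\sum_\nu\Theta_\nu$. Write $\xi^a=\curl\Theta^a$.

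This deformation is almost linear. The chart components of $\xi^a$ are negligible, so Lemma \ref{calc}(c) applies and gives $\nabla X_r=O_\Lambda(\delta^{-1})$. Let $\beta=\Lie_{\tilde D}\Theta^a$. Since $\Theta^a\cdot\hat B=0$, we have $\beta\cdot\hat B=-\Theta^a\cdot[\tilde D,\hat B]\simeq0$. Therefore
\[
\Lie_{\xi^a}\beta\simeq u\,\hat B\cn\beta+(\beta\cdot\hat B)\nabla u\simeq0 .
\]
The same holds for $\Lie_{\tilde B}\Theta^a$. By \eqref{wP},
\begin{equation}\label{linear}
P^a\simeq\Lie_{\tilde D}\Theta^a,\qquad Q^a\simeq\Lie_{\tilde B}\Theta^a,\qquad w^a\simeq(\tilde Du)\hat B,\qquad b^a\simeq(D_{\tilde B}u)\hat B .
\end{equation}

\subsection{Reynolds Stress}
Let $\tilde{\mathcal F}$ be the linearized force of Lemma \ref{mom} at $(\tilde v,\tilde B)$. The change in $\mathcal M$ has three parts.
\begin{itemize}
\item The linear part is the sum of the harmonics $\tilde{\mathcal F}(w_\nu,b_\nu)\simeq f_\nu\hat B$. We cancel it with
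\[
R_\nu=-\mathcal R_{\varphi_\nu}\tilde{\mathcal F}(w_\nu,b_\nu)=O(\delta^{-2}\lambda^{-1}).
\]
\item By Lemma \ref{mom}, the negligible parts of $P^a$ and $Q^a$ contribute the divergence of a negligible matrix. We symmetrize this matrix with $\mathcal R\ddiv$, using Lemma \ref{CZ}.
\item The quadratic part is the divergence of $w^a\otimes w^a-b^a\otimes b^a\simeq(\tA^+u)(\tA^-u)\hat B\otimes\hat B$. By \eqref{uest}, the scalar factor is a sum of harmonics and of a profile $\varrho=O(\delta^{-3}\lambda^{-1})$. Each harmonic contributes a negligible harmonic force, which $\mathcal R_\Phi$ turns into a negligible stress.
\end{itemize}
What remains is a sum of tiny forces, including that of Proposition \ref{check}. This sum has zero spatial mean, since all other terms are divergences. We apply $\mathcal R$ to it, which costs a factor $L\le\lambda^N$ by Lemma \ref{CZ}. With $p'=\tilde p$ we obtain exactly $\mathcal M(v',B')+\nabla p'+\ddiv R'=0$, where $R'$ is symmetric and
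\begin{equation}\label{Rnew}
R'\simeq\tilde R+\sum_\nu R_\nu-\varrho\,\hat B\otimes\hat B,\qquad R'=O_\Lambda(\delta^{-3}\lambda^{-1}).
\end{equation}

\subsection{Energy Flux}

\begin{prop}[Alfv\'en Stage]\label{flux}
There are $d=O(1)$ and $\kappa'=O_\Lambda(\delta^{-3}\lambda^{-1})$ such that, with $D'=\partial_t+v'\cn$,
\[
|R':\nabla v'+D'\kappa'+\varepsilon|\le C\delta^{-5}\lambda^{-1}.
\]
\end{prop}

\begin{proof}
\textbf{The oscillating part.} Since $\hat B\cn v'\simeq0$, equations \eqref{linear} and \eqref{Rnew} give
\[
R':\nabla v'\simeq\tilde R:\nabla\tilde v+\sum_\nu\av{R_\nu:\nabla w_\nu}_\varphi+\sum_\Phi\operatorname{Re}(F_\Phi e^{i\Phi}),\qquad F_\Phi=O(\delta^{-4}).
\]
Define
\[
\kappa'=-\sum_\Phi\operatorname{Re}\frac{F_\Phi e^{i\Phi}}{in_\Phi\Lambda}.
\]
By \eqref{nonres} and \eqref{cost}, $\tilde D\kappa'$ cancels the harmonics up to $O(\delta^{-6}\Lambda^{-1})=O(\delta^{-5}\lambda^{-1})$. By \eqref{linear}, $D'\kappa'\simeq\tilde D\kappa'$.

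\smallskip\textbf{The mean part.} Since $\ddiv R_\nu\simeq-f_\nu\hat B$,
\[
\av{R_\nu:\nabla w_\nu}_\varphi\simeq\av{f_\nu\tilde Du_\nu}_\varphi+\ddiv\av{R_\nu w_\nu}_\varphi .
\]
The operators $\tA^\pm$ commute, so $4f_\nu\tilde Du_\nu=\tA^-(\tA^+u_\nu)^2+\tA^+(\tA^-u_\nu)^2$. By \eqref{uest} and \eqref{sums},
\begin{equation}\label{store}
\sum_\nu\av{f_\nu\tilde Du_\nu}_\varphi=\sum_\nu\tA^{-\sigma}A_\nu^2+O(\delta^{-4}\lambda^{-1})=-\tA^-\kappa^+-\tA^+\kappa^-+O(\delta^{-4}\lambda^{-1}).
\end{equation}
The two terms containing $h'$ have cancelled.

The current $\av{R_\nu w_\nu}_\varphi$ is $O(\delta^{-3}\lambda^{-1})$. Its divergence is therefore $O(\delta^{-3}\lambda^{-1})$ outside $E$. Near $E_i$ its divergence is
\[
\partial_\theta\Gamma_\nu+O(\delta^{-3}\lambda^{-1}),\qquad\Gamma_\nu=\nabla\tilde\theta_i\cdot\av{R_\nu w_\nu}_\varphi .
\]
Only the four packets attached to laminate $i$ are present there, and for these $\nabla\tilde\theta_i=\delta n_\nu^{-1}\nabla\varphi_\nu+O(\lambda^{-38})$. Lemma \ref{wkb} and \eqref{uest} give
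\begin{align*}
R_\nu\nabla\varphi_\nu&=-2\sqrt2\,\varsigma n_\nu\delta^{-2}A_\nu\cos\varphi_\nu\,\hat B+O(\delta^{-2}),\\
w_\nu&=\sqrt2A_\nu\cos\varphi_\nu\,\hat B+O(\delta^{-2}\lambda^{-1}).
\end{align*}
As $R_\nu$ is symmetric, $\Gamma_\nu=-2\varsigma\delta^{-1}A_\nu^2+O(\delta^{-2})$. By \eqref{sums},
\[
\Gamma+\sum_\nu\big(\Gamma_\nu-\av{\Gamma_\nu}_\theta\big)=-4\delta^{-5/2}\big(d+O(\delta^{1/2})\big).
\]
The left side is supported in $E$ and has zero mean in $\theta$. Lemma \ref{fixed} gives an admissible $d=O(1)$ for which it is tiny. For this $d$,
\begin{equation}\label{carry}
\sum_\nu\ddiv\av{R_\nu w_\nu}_\varphi=-\partial_\theta\Gamma+O(\delta^{-3}\lambda^{-1}).
\end{equation}
Adding \eqref{normal}, \eqref{store} and \eqref{carry} proves the claim.
\end{proof}

\section{Conclusion}\label{conclusion}

\subsection{Proof of the Iterative Proposition \ref{iter}}
The tuple $(v',B',p',R',\kappa')$ is a subsolution, because deformations preserve the induction equation and the divergence conditions. The increment $W$ is a pair of curls, and $W=O_\Lambda(\delta^{-1})$. This gives (i). Proposition \ref{flux} gives (ii).

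Let $(U',T',m')$ be the new scales. We have
\[
\nabla v',\nabla B'=O_\Lambda(\delta^{-2}\lambda),\qquad R',\kappa'=O_\Lambda(\delta^{-3}\lambda^{-1}),\qquad D'B',\,D_{B'}B'=O_\Lambda(m+\delta^{-3}\lambda).
\]
So each of the six normalized functions in the definition of the scales is $O_\Lambda(\delta)$. Since $T'\Lambda/\delta=\delta$ and $U'\le1$, Lemma \ref{calc}(b) bounds any $n$ new normalized derivatives of such a function by $(C\delta)^{n+1}n!^2\le n!^2$.

For (iii), integrate by parts:
\[
\int(v'\cdot B'-v\cdot B)=\int\Big[(w+w^a)\cdot(b+b^a)+(P+P^a)\cdot\curl B+(Q+Q^a)\cdot\curl v\Big].
\]
Up to an error of size $C\delta^{-1}$, the integrand on the right is $\frac14\big((\tA^+u)^2-(\tA^-u)^2\big)$. By \eqref{uest} and \eqref{sums}, this is $\delta^{-2}h+O(\delta^{-1})$ plus harmonics. By Lemma \ref{wkb}, harmonics are divergences up to tiny terms. This proves (iii).

Property (iv) holds for the boxes by Lemma \ref{chart}. All other operations are local in $t$. \qed

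\subsection{Convergence of the Scheme}

\begin{prop}\label{limit}
Let $0<c<1$, and let $\lambda_0$ be large in terms of $c$. Suppose that a subsolution on $\T^3\times[-c,1+c]$ satisfies $|B_0|\ge c$ and $|v_0|+|B_0|\le1/c$, and has scales $(U_0,T_0,\lambda_0^{-41})$ with
\[
U_0\le\lambda_0^{-50},\qquad T_0\le\lambda_0^{-1},\qquad U_0T_0\ge\lambda_0^{-200}.
\]
Then there is an uncountable family of weak solutions $v,B\in C^{1/3-}$ with the properties in Theorem \ref{further}. For each of them $B-B_0$ has zero spatial mean, $\varepsilon$ is continuous, and
\[
|(v,B)-(v_0,B_0)|\le\lambda_0^{-1},\qquad|\varepsilon-\varepsilon_0|\le2\lambda_0^{-1/4}U_0^2/T_0 .
\]
If $\gamma<1/3$ and $\lambda_0$ is large in terms of $\gamma$, then also $\|(v,B)-(v_0,B_0)\|_{C^\gamma}\le C(c)\lambda_0^2(U_0^2/T_0)^{1/3}$.
\end{prop}

\begin{proof}
\textbf{Parameters.} We may assume that $\lambda_*$ is increasing and that $\lambda_*(N)\ge2^N$. Let $N_q$ be the largest $N$ with $\lambda_*(N)\le\lambda_q$. Put $m_0=\lambda_0^{-41}$, $\delta_q=\lambda_q^{-1/N_q}$ and
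\begin{gather*}
\lambda_{q+1}=\delta_q^{-28}\lambda_q,\qquad U_{q+1}=\delta_q^{-2}\lambda_q^{-1/2}U_q,\\
T_{q+1}=\delta_q^3\lambda_q^{-1}T_q,\qquad m_{q+1}=\lambda_q^{-1}m_q+\delta_q^{-1}U_q .
\end{gather*}
Then $N_q\ge3000$ is nondecreasing and tends to infinity. Induction gives
\[
U_q\le\lambda_q^{-50},\qquad U_q\le m_q\le\lambda_q^{-41},\qquad m_q\le\frac{m_0}{U_0}\lambda_qU_q,\qquad\frac{U_q^2}{T_q}=\Big(\frac{\lambda_q}{\lambda_0}\Big)^{1/4}\frac{U_0^2}{T_0}.
\]
We also have $\prod_{k<q}\lambda_k=\prod_{k<q}(\lambda_{k+1}/\lambda_k)^{N_k/28}\le\lambda_q^{N_q/28}$. Hence
\[
L_q:=\frac{2\pi}{U_qT_q}\le2\pi\lambda_0^{200}\lambda_q^{N_q/14}\le\lambda_q^{N_q}.
\]

\textbf{Iteration.} Fix a Gevrey function $h:\R\to[0,1]$ with $h=0$ for $t\le1/2$ and $h(1)=1$. Fix a sequence of signs $\epsilon_q$. At step $q$ we pass to the units $(U_q,T_q)$, apply Proposition \ref{iter} with $\lambda_q$, $N_q$ and the function $\epsilon_qh(T_q\,\cdot)$, and return to the original units.

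By (i), the increment $W_q$ satisfies $|W_q|\le\lambda_qU_q\le\lambda_q^{-49}$. So $|B_q|\ge c/2$ and $|v_q|+|B_q|\le2/c$ for all $q$, and \eqref{hyp} holds at every step. The time interval shrinks by at most $\sum_qT_q\le2T_0$ at each end. By (i) again, $|\nabla_{x,t}W_q|\le C/T_{q+1}$. Interpolation gives
\[
\|W_q\|_{C^\gamma}\le Ca_q,\qquad a_q=(\lambda_qU_q)^{1-\gamma}T_{q+1}^{-\gamma},\qquad\frac{a_{q+1}}{a_q}\le\lambda_q^{-\frac{1-3\gamma}2+\frac{100}{N_q}} .
\]
Thus $(v_q,B_q)$ converges in $C^\gamma$ for every $\gamma<1/3$. The $C^\gamma$ bound follows from $a_0\le\lambda_0^2(U_0^2/T_0)^{1/3}$.

By (ii), $|\varepsilon_{q+1}-\varepsilon_q|\le\lambda_q^{-1/4}U_0^2/T_0$, so $\varepsilon_q$ converges uniformly. The errors $R_q$ and $\kappa_q$ tend to zero uniformly. The mean-zero pressures $-\Delta^{-1}\ddiv\ddiv(v_q\otimes v_q-B_q\otimes B_q+R_q)$ converge in $L^2$. Hence the limit solves \eqref{MHD}, and \eqref{relLEB} gives \eqref{LEB} with $\varepsilon=\lim\varepsilon_q$.

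\textbf{Nonuniqueness and cross-helicity.} By (iv), the solutions for all sign sequences coincide for $t\le1/4$. Suppose that two sequences first differ at the index $q$. By (iii), the spatial means of $v\cdot B$ at time $1$ differ by at least
\[
\tfrac32\delta_q^{-2}U_q^2-\tfrac52\sum_{k>q}\delta_k^{-2}U_k^2>0 .
\]
So the solutions are distinct, and at most one of them conserves cross-helicity. We discard that one.

\textbf{Field lines.} Let $x'(r)=B(x(r),t)$. The derivatives of $v_q$ and $B_q$ along this curve are bounded by $(m_q+|B-B_q|)/T_q\le C\lambda_qU_q/T_q$. Hence, for $T_{q+1}<|r-r'|\le T_q$, the increments of $v$ and $B$ between $x(r)$ and $x(r')$ are at most
\[
C\lambda_qU_q=Ca_q^{1/(1-\gamma)}T_{q+1}^{\gamma/(1-\gamma)}\le C|r-r'|^{\gamma/(1-\gamma)} .
\]
Here $C$ is independent of $q$, and $\gamma/(1-\gamma)\to1/2$ as $\gamma\to1/3$.
\end{proof}

\subsection{Proof of the Main Theorem \ref{main}}
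Choose a polynomial $a(t)$ such that $a^2/2$ is close to $e$ in $C^1([0,1])$. For a large integer $n$ set
\[
B_0=\bar B,\qquad v_0=a(t)V,\qquad V=(0,\sin nx_1,\cos nx_1),\qquad R_0=\frac{a'(t)}{n^2}\big(\nabla V+(\nabla V)^\top\big),
\]
and $p_0=\kappa_0=0$. Both fields are orthogonal to $e_1$ and depend only on $(x_1,t)$, and $\ddiv R_0=-a'V$. So this is a subsolution. It has $DB_0=D_{B_0}B_0=0$ and $\varepsilon_0=-aa'$.

Let $K$ be a large constant depending on $a$. Put $U_0=Kn^{-1/2}$, $T_0=(Kn)^{-1}$ and $\lambda_0=U_0^{-1/50}$. For large $n$ the hypotheses of Proposition \ref{limit} hold, and $U_0^2/T_0=K^3$ does not depend on $n$. The estimate in the theorem follows by taking $n$ large.

Finally, $B$ has zero mean. Since $\curl\bar B=\bar B$, the helicity $\int B\cdot\curl^{-1}B$ is close to $(2\pi)^3$ when $\eta$ is small. It is constant in time, as for every weak solution in $L^3$ \cite{KL}. \qed

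\subsection{Proof of Theorems \ref{dense} and \ref{further}}
We place slowly modulated Alfv\'en waves on $(\bar v,\bar B)$ and apply Proposition \ref{limit}. In this subsection $D$, $D_B$ and $\A^\pm$ refer to $(\bar v,\bar B)$, on a compact time interval slightly larger than $[0,1]$.

Choose an analytic function $e(x,t)>0$ such that $-\A^-e$ is uniformly as close to $f$ as we wish. To do so, solve the transport equation for a smooth approximation of $f$, approximate the solution in $C^1$, and add a constant. Cover space-time by finitely many analytic flow boxes $(t,s,a_1,a_2)$ for the commuting fields $D$ and $D_B$. Take Gevrey cutoffs $\chi_1,\chi_2,\dots$ subordinate to them with $\sum_j\chi_j^2=1$. For large $\Omega$, put in box $j$
\[
\varphi_j=j\big(\Omega^3a_1+\Omega(s+t)\big),\qquad\Theta_j=\frac{\sqrt{2e}\,\chi_j}{j^2\,\Omega^6\,|\nabla a_1\times\nabla a_2|}\cos\varphi_j\,\nabla a_2 .
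\]
Let $(v_0,B_0)=(\bar v+w,\bar B+b)$ be the deformation generated by $\Theta=\sum_j\Theta_j$.

In the units $(U,T)=(\Omega^{-2},\Omega^{-1})$ the background satisfies \eqref{hyp} with $\lambda=\Omega^{1/50}$, so Section \ref{charts} applies. We use the corresponding class $O(\cdot)$ but state all sizes in the original units. Thus $D$ and $D_B$ cost at most $\Omega$, and $\nabla$ costs at most $\Omega^3$.

\textbf{The fields.} The vector $\nabla a_1\times\nabla a_2$ is parallel to $\bar B$, so $\xi_j=\curl\Theta_j=O(\Omega^{-3})\bar B+O(\Omega^{-5})$. Let $z_j^\pm=[\A^\pm,\xi_j]$. Since $[\A^\pm,\bar B]=0$, $\A^-\varphi_j=0$ and $\A^+\varphi_j=2j\Omega$,
\begin{gather*}
z_j^+=O(\Omega^{-2})\bar B+O(\Omega^{-4}),\qquad z_j^-=O(\Omega^{-3})\bar B+O(\Omega^{-5}),\\
\tfrac14\av{|z_j^+|^2}_\varphi=\Omega^{-4}\chi_j^2e+O(\Omega^{-5}).
\end{gather*}
The last error does not oscillate, and its derivatives are $O(\Omega^{-5})$ too.

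Let $\xi=\curl\Theta$, and let $\beta$ be $\Lie_D\Theta$ or $\Lie_B\Theta$. Then $\beta=O(\Omega^{-5})$ is orthogonal to $\bar B$. Hence $\Lie_\xi\beta=\curl\beta\times\xi+\nabla(\beta\cdot\xi)=O(\Omega^{-7})$. Lemma \ref{calc}(c) gives $\nabla X_r=O(1)$. By \eqref{wP}, the potentials differ from their linear parts by $O(\Omega^{-7})$, and $w\pm b=\sum_jz_j^\pm+O(\Omega^{-4})$.

\textbf{The stress.} The linearized force of the $j$-th wave is $F_j=\A^-z_j^++z_j^-\cn(\bar v+\bar B)=O(\Omega^{-2})$. Put $R_j=-\mathcal R_{\varphi_j}F_j=O(\Omega^{-5})$. By Lemmas \ref{mom} and \ref{CZ}, the pair $(v_0,B_0)$ solves the relaxed momentum equation with a symmetric stress
\[
R_0=\sum_jR_j-(w\otimes w-b\otimes b)+O(\Omega^{-6}\log\Omega).
\]
Here $w\otimes w-b\otimes b=O(\Omega^{-5})\bar B\otimes\bar B+O(\Omega^{-6})$.

\textbf{The flux.} We have $\nabla v_0=O(\Omega)$ and $\bar B\cn v_0=O(1)$. With $w_j=(z_j^++z_j^-)/2$, it follows that
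\[
R_0:\nabla v_0=\sum_{j,k}R_j:\nabla w_k+O(\Omega^{-5}\log\Omega).
\]
Up to $O(\Omega^{-5})$, the non-oscillating part of the sum equals $\sum_j\av{F_j\cdot w_j}_\varphi$, and hence $\Omega^{-4}\A^-e$. The rest of the sum is $O(\Omega^{-4})$. Its phases are $\varphi_j\pm\varphi_k$, with $D(\varphi_j\pm\varphi_k)=(j\pm k)\Omega\ne0$. As in Proposition \ref{flux}, the material derivative of some $\kappa_0=O(\Omega^{-5})$ cancels it up to $O(\Omega^{-5})$. Therefore
\[
\varepsilon_0=-\Omega^{-4}\A^-e+O(\Omega^{-5}\log\Omega).
\]

Put $\lambda_0=\Omega^{1/50}$, $U_0=K\Omega^{-5/2}$ and $T_0=(K\Omega)^{-1}$, with $K$ large and independent of $\Omega$. By Lemma \ref{calc}(b), the hypotheses of Proposition \ref{limit} hold, and $U_0^2/T_0=K^3\Omega^{-4}$. As $\Omega\to\infty$, the resulting solutions converge to $(\bar v,\bar B)$ in every $C^\gamma$ with $\gamma<1/3$, and $\Omega^4\varepsilon\to-\A^-e$ uniformly. A diagonal choice of $e$ and $\Omega$ proves Theorem \ref{dense}. In both constructions, Theorem \ref{further} is part of Proposition \ref{limit}. \qed

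\section{Lagrangian Identities}\label{lagr}

Let $V$ be $D$ or $D_B$, with spatial part $u=v$ or $u=B$. For a vector field $\xi$, and for a potential $P$ regarded as a one-form, we write
\[
[V,\xi]=V\xi-\xi\cn u,\qquad\Lie_VP=VP+(\nabla u)^\top P,\qquad X_*P=(\nabla X^{-1})^\top P\circ X^{-1}.
\]
For any spatial field $u$ we abbreviate $\Lie_u=\Lie_{u\cn}$, so that $\Lie_uP=\curl P\times u+\nabla(P\cdot u)$. We have $\curl\Lie_VP=[V,\curl P]$, and $\curl$ commutes with volume-preserving pushforwards. The matrix $P^\times$ has entries $\epsilon^{ijk}P^k$, so that $\ddiv P^\times=\curl P$.

The formulas \eqref{wP} below are a form of the Lagrangian perturbation lemma of \cite{GS1}.

\begin{lemma}[Deformations]\label{deform}
Let $(v,B)$ be divergence-free and solve the induction equation. Let $X_r$ be the flow of $\xi=\curl\Theta$ at frozen time. Define the \emph{deformation generated by} $\Theta$ by $(X_1)_*D=D+w\cn$ and $(X_1)_*B=B+b$. Then $(v+w,B+b)$ solves the induction equation, and
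\begin{equation}\label{wP}
\begin{gathered}
w=\int_0^1(X_r)_*[D,\xi]\,dr=\curl P,\\
P=\int_0^1(X_r)_*\Lie_D\Theta\,dr=\Lie_D\Theta-\int_0^1(1-r)(X_r)_*\Lie_\xi\Lie_D\Theta\,dr .
\end{gathered}
\end{equation}
Here $\Lie_\xi$ commutes with $(X_r)_*$. The same formulas with $D_B$ in place of $D$ give $b=\curl Q$. Moreover,
\begin{equation}\label{faraday}
\Lie_DQ-\Lie_BP+b\times w=\nabla\psi .
\end{equation}
If $w_r,b_r,P_r,Q_r$ denote the integrals from $0$ to $r$, then
\begin{equation}\label{psi}
\psi=\int_0^1(\partial_rP_r\cdot b_r-\partial_rQ_r\cdot w_r)\,dr .
\end{equation}
For two successive deformations, \eqref{faraday} holds for the sums of the increments and of the potentials, with $\psi=\psi^{(1)}+\psi^{(2)}+P^{(2)}\cdot b^{(1)}-Q^{(2)}\cdot w^{(1)}$.
\end{lemma}

\begin{proof}
Pushforwards preserve brackets, and $\partial_r(X_r)_*=-(X_r)_*\Lie_\xi$. This gives the induction equation and \eqref{wP}.

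Let $D_r$, $B_r$ and $\Theta_r$ be the pushforwards of $D$, $B$ and $\Theta$ by $X_r$. Then $\partial_rP_r=\Lie_{D_r}\Theta_r$ and $\partial_rQ_r=\Lie_{B_r}\Theta_r$. By the formula for $\Lie_u$, the $r$-derivative of $\Lie_DQ_r-\Lie_BP_r+b_r\times w_r$ is
\[
(\Lie_{D_r}\Lie_{B_r}-\Lie_{B_r}\Lie_{D_r})\Theta_r+\nabla(\partial_rP_r\cdot b_r-\partial_rQ_r\cdot w_r).
\]
The first term vanishes because $D_r$ and $B_r$ commute. This proves \eqref{faraday} and \eqref{psi}. The last claim follows by adding the two identities \eqref{faraday} and using the formula for $\Lie_u$ with $u=w^{(1)}$ and $u=b^{(1)}$.
\end{proof}

\begin{lemma}[Momentum]\label{mom}
Let $w=\curl P$ and $b=\curl Q$. Then
\[
\mathcal M(v+w,B+b)-\mathcal M(v,B)=\mathcal F(w,b)+\ddiv(w\otimes w-b\otimes b),
\]
where $\mathcal F(w,b)=Dw+w\cn v-D_Bb-b\cn B=\ddiv\mathcal S(P,Q)$ and
\[
\mathcal S(P,Q)=(DP-D_BQ)^\times+2\sym\big(\nabla v\,P^\times-\nabla B\,Q^\times\big).
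\]
For matrix fields $\mathsf P,\mathsf Q$ there is a tensor $\mathsf N^{ijk}=-\mathsf N^{ikj}$ such that $\mathcal S(\ddiv\mathsf P,\ddiv\mathsf Q)-\ddiv\mathsf N$ is symmetric, where $(\ddiv\mathsf N)^{ij}=\partial_k\mathsf N^{ijk}$. It is a fixed linear function of
\[
\mathsf C=D\mathsf P-\mathsf P(\nabla v)^\top-D_B\mathsf Q+\mathsf Q(\nabla B)^\top .
\]
It satisfies $\ddiv\ddiv\mathsf N=0$ and $\ddiv\mathsf N:\nabla v=\partial_k(\mathsf N^{ijk}\partial_jv^i)$.
\end{lemma}

\begin{proof}
For any matrix field $A$ we have $V\ddiv A=\ddiv(VA-A(\nabla u)^\top)$. If $A$ is antisymmetric, we also have $(\ddiv A)\cn u=\ddiv(\nabla u\,A)$. Taking $A=P^\times$ and $A=Q^\times$ gives $\mathcal F=\ddiv\mathcal S$.

By the first of these formulas, the antisymmetric part of $\mathcal S(\ddiv\mathsf P,\ddiv\mathsf Q)$ is $\partial_kC^{ijk}$, where $C^{ijk}=\epsilon^{ijl}\mathsf C^{lk}$. Following Belinfante \cite{Be}, take $\mathsf N^{ijk}=C^{ijk}-C^{ikj}-C^{jki}$. It is antisymmetric in $(j,k)$, and $C^{ijk}-\mathsf N^{ijk}$ is symmetric in $(i,j)$. The last two identities follow from the antisymmetry.
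\end{proof}

\begin{lemma}[Energy]\label{energy}
Let $(v,B,p,R,\kappa)$ be a subsolution, and put $\omega=\curl v$ and $\jmath=\curl B$.
\begin{enumerate}
\item[(a)] If $(\tilde v,\tilde B)=(v+w,B+b)$ is a subsolution with pressure $p+\pi$ and stress $\tilde R$, then
\begin{gather*}
\tilde R:\nabla\tilde v-R:\nabla v=\tfrac12\tilde D(|w|^2+|b|^2)-D_{\tilde B}(w\cdot b)+\ddiv(\pi w+\tilde Rw)+\mathcal N,\\
\mathcal N=(w\otimes w-b\otimes b+\tilde R-R):\nabla v+(w\times b)\cdot\jmath-w\cdot\ddiv R .
\end{gather*}
An additional force $F$ in the new momentum equation changes this identity only by the term $F\cdot w$.
\item[(b)] For all vector fields $P$ and $Q$,
\begin{multline*}
-\mathcal S(P,Q):\nabla v+(\Lie_DQ-\Lie_BP)\cdot\jmath-\curl P\cdot\ddiv R\\
=D(P\cdot\omega+Q\cdot\jmath)-D_B(Q\cdot\omega+P\cdot\jmath)+\ddiv(\ddiv R\times P).
\end{multline*}
\end{enumerate}
\end{lemma}

\begin{proof}
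(a) The increments solve
\begin{gather*}
\tilde Dw+w\cn v-D_{\tilde B}b-b\cn B+\nabla\pi+\ddiv(\tilde R-R)=0,\\
\tilde Db+w\cn B-D_{\tilde B}w-b\cn v=0 .
\end{gather*}
Multiply these equations by $w$ and $b$ and add them. Then use $b\cdot(w\cn B)-w\cdot(b\cn B)=(w\times b)\cdot\jmath$ and $w\cdot\ddiv\tilde R=\ddiv(\tilde Rw)-\tilde R:\nabla w$.

(b) We have $P^\times:\nabla v=-P\cdot\omega$ and $V\nabla v=\nabla Vv-\nabla v\nabla u$. Hence
\[
\big((VP)^\times+2\sym(\nabla u\,P^\times)\big):\nabla v=-V(P\cdot\omega)+P\cdot\big(\curl Vv+\nabla u^i\times\nabla v^i\big).
\]
Apply this to $(D,P)$ and to $(D_B,Q)$. The momentum and induction equations give
\[
\curl Dv=[D_B,\jmath]-\curl\ddiv R,\qquad\curl D_Bv=\curl DB=[D,\jmath]-\nabla B^i\times\nabla v^i .
\]
Therefore
\[
-\mathcal S(P,Q):\nabla v=D(P\cdot\omega)-D_B(Q\cdot\omega)-P\cdot[D_B,\jmath]+Q\cdot[D,\jmath]+P\cdot\curl\ddiv R .
\]
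Now use $V(P\cdot\jmath)=\Lie_VP\cdot\jmath+P\cdot[V,\jmath]$ and the formula for the divergence of a cross product.
\end{proof}

\section{Charts and Estimates}\label{charts}

Throughout this section $(v,B)$ has scales $(1,1,m)$ and satisfies \eqref{hyp}.

\subsection{Gevrey Bounds}
We recall some classical facts in their uniform form. On a Euclidean domain put $\|f\|_\rho=\sum_{n\ge0}\rho^n\|\nabla^nf\|_\infty/n!^2$, and let $[f]_\rho$ be the same sum over $n\ge1$. A family is \emph{uniformly Gevrey} if $\|f\|_\rho$ is bounded on it for some $\rho>0$. The norm $\|\cdot\|_\rho$ is submultiplicative. If $n_1+\dots+n_l=n$ with all $n_k\geq1$, then $l!\,n_1!\cdots n_l!\le n!$. So Fa\`a di Bruno's formula gives
\begin{equation}\label{faa}
[f\circ X]_\rho\le\sum_{l\ge1}\frac{\|\nabla^lf\|_\infty}{l!^2}\,[X]_\rho^l ,
\end{equation}
and the same holds for the truncated sums.

Uniform Gevrey bounds are therefore stable under composition. They are also stable under solving ordinary differential equations for bounded times. Indeed, for the flow $X_r$ of a field $f$, the right side of \eqref{faa} bounds the growth rate of $[X_r]_\rho$, which stays small if $\rho$ is small. Only spatial derivatives of $f$ of order at least one enter this argument. Parameters, including the time of the flow, can be treated as additional variables.

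Finally, $\|\nabla f\|_{\rho'}\le C(\rho_0)(\rho-\rho')^{-2}\|f\|_\rho$ for $\rho_0/2\le\rho'<\rho\le\rho_0$. Use this $n$ times with $\rho-\rho'=\rho_0/(2n)$. If $f$ and the coefficients of the vector fields $V_k$ are uniformly Gevrey, we obtain
\begin{equation}\label{words}
|V_1\cdots V_nf|\le C^{n+1}n!^2 .
\end{equation}

\subsection{Chart Construction}
Charts that straighten $D$ and $D_B$ were introduced for this problem in \cite{GS1}. Ours have length comparable to $|B|$ along the field.

\begin{lemma}[Charts]\label{chart}
There is an absolute constant $r_0>0$ such that every point $(x_0,t_0)$ with $t_1+\frac12\le t_0\le t_2-\frac12$ is the centre of a coordinate cube $|t-t_0|,|s|,|a_1|,|a_2|<r_0$ with the following properties.
\begin{enumerate}
\item[(a)] $D=\partial_t$ and $D_B=\partial_s$. The vectors $\nabla a_1,\nabla a_2$ are $O(1)$ and are within $1/10$ of an orthonormal pair, and $\nabla s=O(\lambda^{-40})$.
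\item[(b)] A function is $O(1)$ if and only if it is uniformly Gevrey in these coordinates. It is $O_\Lambda(1)$ if and only if it is uniformly Gevrey in the coordinates multiplied by $\Lambda$.
\item[(c)] For $Z\in\{D,D_B,\partial_1,\partial_2,\partial_3\}$,
\begin{equation}\label{straight}
|B|^{-1},\ \ Z\hat B,\ \ \hat B\cn v=O(\lambda^{-40}),\qquad\hat B\cn=|B|^{-1}D_B .
\end{equation}
\end{enumerate}
Moreover, $\T^3_L\times[t_1+1,t_2-1]$ is covered by concentric smaller cubes, called \emph{boxes}, each of which meets a bounded number of others. They can be given boundedly many colours so that boxes which meet have different colours. There are $\eta_j=O(1)$, supported in the middle halves of the boxes, with $\sum_j\eta_j^2=1$. The choices up to time $t$ depend only on $(v,B)$ up to time $t+1$.
\end{lemma}

\begin{proof}
Let $e_1,e_2$ be an orthonormal basis of $B(x_0,t_0)^\perp$, and let $M=|B(x_0,t_0)|$. Start at $y+a_1e_1+a_2e_2$, follow $B(\cdot,t_0)$ for time $s$, and then follow $v$ from time $t_0$ to time $t$. Call the endpoint $\Psi(y;t,s,a)$. By the flow estimate above, $\nabla_y\Psi$ is uniformly Gevrey in $a$. Since $D$ and $D_B$ commute,
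\[
\partial_t^k\partial_s^l\big[f(\Psi,t)\big]=(D^kD_B^lf)(\Psi,t).
\]
Apply \eqref{faa} in the variable $a$ to the right side, and use $(n+n')!\le2^{n+n'}n!\,n'!$. This shows that $f(\Psi,t)$ is uniformly Gevrey in $(t,s,a)$ whenever $f=O(1)$, uniformly in $y$. After dilation, the same argument applies to $O_\Lambda(1)$.

In particular this applies to $\nabla v$ and $\nabla B$, which are the coefficients of the linear equations for $\nabla_y\Psi$. So $\nabla_y\Psi$ is uniformly Gevrey in $(t,s,a)$ and is within $Cr_0$ of the identity. It also applies to $ZB/M=O(\lambda^{-40})$. Since $D_Bv=DB$, this gives (c).

The chart is $(t,s,a)\mapsto(\Psi(x_0;t,s,a),t)$. At fixed $t$, its differential in the variables $(a_1,a_2,Ms)$ is within $Cr_0$ of a fixed orthogonal matrix. Its image has diameter at most $Cr_0L$. For small $r_0$ it is therefore injective, and inverting the differential gives (a). The $\partial_k$ now have uniformly Gevrey coefficients in the chart, so \eqref{words} gives the remaining implication in (b).

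For the cover, use the Riemannian metric on space-time whose dual norm is $|\alpha|^2=\sum_Z\alpha(Z)^2$. By (a), it is uniformly comparable to the Euclidean metric in each chart. Fix absolute constants $r\ll r_1\ll r_0$. For each $t_0\in r\mathbb Z$ choose a maximal $r$-separated set of centres at time $t_0$, and take the boxes of radius $r_1$. The concentric cubes of radius $r_1/4$ cover, and a volume count bounds the number of neighbours of each box. Colour the boxes greedily in order of increasing $t_0$. To obtain the $\eta_j$, transplant a fixed Gevrey bump function to each box and normalize.
\end{proof}

\begin{lemma}[Calculus]\label{calc}
The following statements hold, also in the presence of auxiliary parameters.
\begin{enumerate}
\item[(a)] The classes $O$ and $O_\Lambda$ are stable under products, and under composition with analytic functions on compact sets. A frozen derivative preserves $O(\rho)$, and a derivative maps $O_\Lambda(\rho)$ to $O_\Lambda(\Lambda\rho)$. If the first derivatives of the phases are $O(\Lambda)$, then an $O(\rho)$ profile evaluates to an $O_\Lambda(\rho)$ function.
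\item[(b)] Let $w,b=O_\Lambda(\rho)$ with $\rho\ge1$, and let $f=O_\Lambda(1)$. Then any $n$ of the operators $D+w\cn$, $D_B+b\cn$, $\partial_k$, applied to $f$, give a function bounded by $C^{n+1}(\rho\Lambda)^nn!^2$. The same holds with $\Lambda$ replaced by $1$.
\item[(c)] Let $\xi$ be a vector field in $x$ or in $(x,\theta)$ whose chart components are $O(\delta)$, respectively $O_\Lambda(\delta/\Lambda)$. Then for $|r|\le1$, composition with its flow $X_r$ preserves $O(\rho)$, respectively $O_\Lambda(\rho)$. In particular $X_r-\mathrm{id}$ obeys the bounds of $\xi$, and $f\circ X_r-f$ obeys those of $\xi\cn f$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{chart}(b), these are the Euclidean facts above, read in the charts or in the dilated charts. In (c) the flow moves points by at most $C\delta$ in these coordinates, so it stays in a chart. The last sentence follows from $f\circ X_r-f=\int_0^r(\xi\cn f)\circ X_{r'}\,dr'$.
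\end{proof}

\subsection{Three Solution Operators}

\begin{lemma}[Singular Integrals]\label{CZ}
The operators $\partial_k\partial_l\Delta^{-1}$ map $O(1)$ profiles in $(x,t,\tau)$ to $O(\log L)$, and they map $O_\Lambda(1)$ to $O_\Lambda(\Lambda\log L)$. The operator $\mathcal R$ maps $O(1)$ functions to $O(L)$, and $O_\Lambda(1)$ to $O_\Lambda(L)$.
\end{lemma}

\begin{proof}
Let $|z|$ be the distance to the origin in $\T^3_L$. The Green function satisfies $|\nabla^nG_L(z)|\le C^nn!\,|z|^{-1-n}$ for $n\ge1$. With a Gevrey cutoff $\eta$ at unit scale,
\[
\partial_k\partial_l\Delta^{-1}f=(\eta\,\partial_kG_L)*\partial_lf+\partial_l\big((1-\eta)\partial_kG_L\big)*f .
\]
These two kernels, and the kernel $\nabla G_L$ in $\mathcal R$, satisfy $|\nabla^nK(z')|\le C^{n+1}n!^2|z|^{-n}K_0(z)$ whenever $|z|/2\le|z'|\le2|z|$. Here $K_0$ is, respectively,
\[
|z|^{-2}1_{|z|\le C},\qquad\min(1,|z|^{-3}),\qquad|z|^{-2}.
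\]
The integrals of these functions are at most $C$, $C\log L$ and $CL$.

The maps $\Psi(\cdot\,;t,s,a)$ in the proof of Lemma \ref{chart} preserve volume. Hence
\[
(K*f)(\Psi(x_0),t)=\int K\big(\Psi(x_0)-\Psi(y)\big)\,f(\Psi(y),t)\,dy .
\]
Take the representative of $y$ nearest to $x_0$. The quotient $(\Psi(x_0)-\Psi(y))/|x_0-y|$ is an average of $\nabla_y\Psi$ applied to a unit vector. So it is uniformly Gevrey in $(t,s,a)$ and is within $Cr_0$ of that vector. By \eqref{faa}, the first factor in the integral is $K_0(x_0-y)$ times a uniformly Gevrey function. The second factor was estimated in Lemma \ref{chart}. Integrate in $y$ and use Lemma \ref{chart}(b).
\end{proof}

\begin{lemma}[Oscillatory Inverse Divergence]\label{wkb}
Let $f=O(\rho)$ be a vector profile with zero mean in an angle $\Phi$. Suppose that the gradient $k$ of its phase satisfies $k=O(\mu)$ and $|k|\ge\mu/C$ on the support of $f$. Write the total gradient as $\nabla=k\,\partial_\Phi+\nabla'$, and suppose that $\nabla'$ maps $O(1)$ to $O(\delta\mu)$. Then there is a symmetric profile $\mathcal R_\Phi f=O(\rho/\mu)$ with
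\[
\ddiv\mathcal R_\Phi f=f+O(\rho\lambda^{-3N}),\qquad(\mathcal R_\Phi f)k=\partial_\Phi^{-1}f+O(\delta\rho).
\]
The operator $\mathcal R_\Phi$ is linear, is local in the other variables, and preserves Fourier modes in $\Phi$.
\end{lemma}

\begin{proof}
Let $\mathcal R_0f=|k|^{-2}\partial_\Phi^{-1}\big(f\otimes k+k\otimes f-(f\cdot k)\Id\big)$. Then $(\mathcal R_0f)k=\partial_\Phi^{-1}f$ and $\ddiv\mathcal R_0f=f+\ddiv'\mathcal R_0f$. The operator $\ddiv'\mathcal R_0$ gains a factor $\delta$. Take $\mathcal R_\Phi=\mathcal R_0\sum_{0\le n<3N^2}(-\ddiv'\mathcal R_0)^n$.
\end{proof}

\begin{lemma}[Approximate Fixed Points]\label{fixed}
Let $\mathcal G$ map the $O(1)$ elements of a linear space of profiles to $O(1)$ elements of that space. Suppose that this remains true for profiles depending on an auxiliary parameter, with $\mathcal G$ applied at each value of the parameter. Then for every $u_0=O(1)$ in the space there is $u=O(1)$ in the space with
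\[
u=u_0+\delta^{1/4}\mathcal G(u)+O(\lambda^{-3N}).
\]
\end{lemma}

\begin{proof}
Suppose that $u=O(1)$ and $u'-u=O(\rho)$, with $\rho\le1$. The family $u_r=u+r(u'-u)/\rho$, $r\in[0,1]$, is $O(1)$ with $r$ as a parameter. Hence $\partial_r\mathcal G(u_r)=O(1)$. Integrating over $[0,\rho]$ gives $\mathcal G(u')-\mathcal G(u)=O(\rho)$.

The iterates $u_{n+1}=u_0+\delta^{1/4}\mathcal G(u_n)$ therefore satisfy $u_{n+1}-u_n=O(\delta^{(n+1)/4})$. We stop at $n=12N^2$. The number of steps, and so every constant, depends only on $N$.
\end{proof}

The three maps to which we applied Lemma \ref{fixed} were estimated using only Lemmas \ref{calc}, \ref{CZ} and \ref{wkb}, together with means and primitives in the angles. All these operations allow auxiliary parameters, so the hypothesis holds in each case.

\begin{thebibliography}{99}
\bibitem{AV} S. Armstrong and V. Vicol, \emph{Anomalous diffusion by fractal homogenization}, Ann. PDE 11 (2025).
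\bibitem{BBV} R. Beekie, T. Buckmaster and V. Vicol, \emph{Weak solutions of ideal MHD which do not conserve magnetic helicity}, Ann. PDE 6 (2020).
\bibitem{Be} F. J. Belinfante, \emph{On the current and the density of the electric charge, the energy, the linear momentum and the angular momentum of arbitrary fields}, Physica 7 (1940).
\bibitem{CKS} R. Caflisch, I. Klapper and G. Steele, \emph{Remarks on singularities, dimension and energy dissipation for ideal hydrodynamics and MHD}, Comm. Math. Phys. 184 (1997).
\bibitem{DK} C. De Lellis and H. Kwon, \emph{On nonuniqueness of H\"older continuous globally dissipative Euler flows}, Anal. PDE 15 (2022).
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. 193 (2013).
\bibitem{DR} J. Duchon and R. Robert, \emph{Inertial energy dissipation for weak solutions of incompressible Euler and Navier--Stokes equations}, Nonlinearity 13 (2000).
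\bibitem{EPP} A. Enciso, J. Pe\~nafiel-Tom\'as and D. Peralta-Salas, \emph{H\"older continuous dissipative solutions of ideal MHD with nonzero helicity}, arXiv:2507.23749.
\bibitem{FLS1} D. Faraco, S. Lindberg and L. Sz\'ekelyhidi Jr., \emph{Bounded solutions of ideal MHD with compact support in space-time}, Arch. Ration. Mech. Anal. 239 (2021).
\bibitem{FLS2} D. Faraco, S. Lindberg and L. Sz\'ekelyhidi Jr., \emph{Magnetic helicity, weak solutions and relaxation of ideal MHD}, Comm. Pure Appl. Math. 77 (2024).
\bibitem{Ga} S. Galtier, \emph{On the origin of the energy dissipation anomaly in (Hall) magnetohydrodynamics}, J. Phys. A 51 (2018).
\bibitem{GS1} M. Giardi and L. Sz\'ekelyhidi Jr., \emph{$C^{1/5^-}$ convex integration solutions of ideal MHD}, arXiv:2604.12091.
\bibitem{GS2} M. Giardi and L. Sz\'ekelyhidi Jr., \emph{Onsager's conjecture for ideal magnetohydrodynamics}, arXiv:2609.19506.
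\bibitem{GKN} V. Giri, H. Kwon and M. Novack, \emph{The $L^3$-based strong Onsager theorem}, arXiv:2305.18509.
\bibitem{GR} V. Giri and R.-O. Radu, \emph{The Onsager conjecture in 2D: a Newton--Nash iteration}, Invent. Math. 238 (2024).
\bibitem{GoSr} P. Goldreich and S. Sridhar, \emph{Toward a theory of interstellar turbulence II: strong Alfv\'enic turbulence}, Astrophys. J. 438 (1995).
\bibitem{I1} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. 188 (2018).
\bibitem{I2} P. Isett, \emph{Nonuniqueness and existence of continuous, globally dissipative Euler flows}, Arch. Ration. Mech. Anal. 244 (2022).
\bibitem{KL} E. Kang and J. Lee, \emph{Remarks on the magnetic helicity and energy conservation for ideal magneto-hydrodynamics}, Nonlinearity 20 (2007).
\bibitem{MNY} C. Miao, Y. Nie and W. Ye, \emph{On Onsager-type conjecture for the Els\"asser energies of the ideal MHD equations}, arXiv:2504.06071.
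\bibitem{PP} H. Politano and A. Pouquet, \emph{von K\'arm\'an--Howarth equation for magnetohydrodynamics and its consequences on third-order longitudinal structure and correlation functions}, Phys. Rev. E 57 (1998).
\end{thebibliography}

\end{document}
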